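\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Inversion symmetry and spherical symmetry\\ for Skyrmions and monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the \emph{hedgehog Skyrmion} has the least energy among all smooth maps of odd degree on $\R^3$ which are symmetric under the inversion $x\mapsto-x$, and we characterize the equality case. We also prove that the \emph{'t~Hooft--Polyakov monopole} has the least energy among inversion symmetric Yang--Mills--Higgs fields, for every positive Higgs coupling. Both results rely on a symmetrization of connections by their holonomy along projective lines. The minimality conjectures without any symmetry assumption are not proved here. For smooth minimizers, our results reduce them to invariance under a single involution.
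\end{abstract}

\section{Introduction and main results}

\emph{Skyrmions} and \emph{monopoles} are the two basic topological solitons in three space dimensions. In each model there is a spherically symmetric solution of unit charge, which has been regarded as the ground state since its discovery. Proving this is a long-standing problem. The fields are vector valued and topologically constrained, so that the maximum principle and the usual rearrangements do not apply. Except for the monopole with a massless Higgs field, the topological lower bounds on the energy are not achieved either.

In this article we solve both problems in the class of \emph{inversion symmetric} fields. These are the fields invariant under the parity transformation of the model. No continuous symmetry is assumed, and there is no small or large parameter.

\medskip We identify $\R^4=\R\oplus\R^3$ with the quaternions and $\Sph^3$ with the unit quaternions. The \emph{Skyrme energy} of $U:\R^3\to\Sph^3$ is
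\[
\mathcal E[U]:=\int_{\R^3}\Big(|\nabla U|^2+\sum_{i<j}|\partial_iU\wedge\partial_jU|^2\Big)\,dx\,.
\]
We normalize the vacuum by $U(x)\to-1$ as $|x|\to\infty$, so that $U$ has a degree. With $r=|x|$, a \emph{hedgehog} is a map $U=\cos f(r)+\sin f(r)\,x/r$. It is a critical point if
\begin{equation}\label{ODE}
(r^2+2\sin^2f)\,f''+2\,r f'+\sin(2f)\Big(f'^2-1-\frac{\sin^2f}{r^2}\Big)=0\,,\quad f(0)=0\,,\quad f(\infty)=\pi\,.
\end{equation}
We shall use the following classical facts: see \cite{KL,MT} and also \cite{CDSS,MS}. Problem \eqref{ODE} has a solution $f_\star$ which extends to a smooth odd function on $\R$, with $f_\star'>0$ on $[0,\infty)$ and, for some $\ell>0$,
\begin{equation}\label{asym}
\pi-f_\star(r)\sim\ell\,r^{-2}\,,\quad f_\star'(r)\sim2\,\ell\,r^{-3}\quad\text{as}\quad r\to\infty\,.
\end{equation}
The corresponding hedgehog $U_\star$ is the \emph{Skyrmion}. Our main result is the following.

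\begin{theorem}\label{Thm:S}
Let $U:\R^3\to\Sph^3$ be a smooth map of odd degree, with $U(x)\to-1$ as $|x|\to\infty$, such that
\begin{equation}\label{invS}
U(-x)=U(x)^{-1}\quad\forall\,x\in\R^3\,.
\end{equation}
Then $\mathcal E[U]\ge\mathcal E[U_\star]$. Equality holds if and only if $U=\cos f_\star(r)+\sin f_\star(r)\,Ox/r$ for some $O\in\mathrm O(3)$.
\end{theorem}

\noindent Condition \eqref{invS} says that $\Re U$ is even and $\Im U$ is odd. It holds, for instance, if $U$ commutes with the reflections in three orthogonal planes.

\medskip Our second result is about pairs $(A,\Phi)$, where $A=\sum_jA_j\,dx_j$ and $A_j$, $\Phi$ take values in $\R^3$. Set
\[
F_{ij}:=\partial_iA_j-\partial_jA_i+A_i\times A_j\,,\quad|F|^2:=\sum_{i<j}|F_{ij}|^2\,,\quad D_j\Phi:=\partial_j\Phi+A_j\times\Phi\,.
\]
For $\lambda>0$, the \emph{Yang--Mills--Higgs energy} is
\[
\mathcal M[A,\Phi]:=\int_{\R^3}\Big(\tfrac12\,|F|^2+\tfrac12\,|D\Phi|^2+\tfrac\lambda4\,(|\Phi|^2-1)^2\Big)\,dx\,.
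\]
On the spherically symmetric fields
\begin{equation}\label{ansatz}
A_j=\big(1-K(r)\big)\,\frac{e_j\times x}{r^2}\,,\quad\Phi=\pm\,h(r)\,\frac xr\,,
\end{equation}
it takes the value $4\pi\,\mathsf m[K,h]$, where
\[
\mathsf m[K,h]:=\int_0^\infty\Big(K'^2+\frac{(1-K^2)^2}{2\,r^2}+\frac{r^2h'^2}2+K^2h^2+\frac\lambda4\,r^2\,(h^2-1)^2\Big)\,dr\,.
\]
According to \cite{TFS}, $\mathsf m$ achieves its infimum $\mathsf m_\lambda$ under the conditions $K(0)=h(\infty)=1$ and $K(\infty)=h(0)=0$. We call \eqref{ansatz} a \emph{'t~Hooft--Polyakov monopole} if $(K,h)$ is a minimizer.

\begin{theorem}\label{Thm:M}
Let $\lambda>0$. Assume that $(A,\Phi)$ is smooth and, in some gauge,
\begin{equation}\label{invM}
A_j(-x)=-A_j(x)\,,\quad\Phi(-x)=-\Phi(x)\quad\forall\,x\in\R^3\,.
\end{equation}
Then $\mathcal M[A,\Phi]\ge4\pi\,\mathsf m_\lambda$. Equality holds if and only if $(A,\Phi)$ is gauge equivalent to a 't~Hooft--Polyakov monopole.
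\end{theorem}

\noindent No assumption on the magnetic charge is needed in Theorem \ref{Thm:M}.

Let us be clear about what remains open. We do not prove that a minimizer of unit charge satisfies \eqref{invS} or \eqref{invM}, so the unrestricted conjectures are not settled. Our theorems show that a smooth minimizer is spherically symmetric as soon as it has a centre of inversion in the sense of \eqref{invS} or \eqref{invM}.

\medskip The proofs have three ingredients.
\begin{itemize}
\item[$\rhd$] \emph{A symmetrization by holonomy.} An inversion symmetric connection lives on $\R\mathrm P^2\times(0,\infty)$. For each plane $P$ through the origin, the holonomy along the projective line $P\cap\{|x|=r\}$ defines a radial profile $K_P(r)$. The Yang--Mills energy dominates the average over $P$ of the energies of these profiles. Theorem \ref{Thm:M} follows easily.
\item[$\rhd$] \emph{An inequality for loops.} The quartic term of $\mathcal E$ is a Yang--Mills energy and is controlled by $K_P$. The quadratic term is controlled by a second profile $a_P$, the mean of $\Re U$ on the circle. A sharp inequality shows that a mismatch costs an energy which is \emph{linear} in $|K_P-a_P|$.
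\item[$\rhd$] \emph{A calibration.} This cost exceeds whatever can be gained by separating the two profiles. The reason is a pointwise bound on $\Delta f_\star$.
\end{itemize}

Let us situate these results in the literature. The Skyrme model goes back to \cite{Skyrme}. Faddeev's bound \cite{Faddeev} reads $\mathcal E[U]\ge12\pi^2\,|\deg U|$, while numerically $\mathcal E[U_\star]\approx1.232\times12\pi^2$. The existence of a minimizer of degree one is studied in \cite{Esteban,LY}. Existence and uniqueness within the hedgehog class are obtained in \cite{KL,MT}, and linear stability in that class is proved in \cite{CDSS}. The monopole was found in \cite{tHooft,Polyakov} and constructed rigorously in \cite{TFS}. It is a global minimizer when $\lambda=0$, by the Bogomolny bound. We refer to \cite{JT,MS} for both models. We know of no published proof of minimality, for $U_\star$ or for a monopole with arbitrary $\lambda>0$, in a class defined by a finite symmetry group.

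Global minimality has recently been proved for several related solitons: the Ginzburg--Landau vortex in a ball \cite{IN}, planar chiral skyrmions \cite{Li}, and the Hopf map on $\Sph^3$ \cite{WZ}. These results do not cover the two models considered here.

Some of our tools are borrowed. Averaging over the lines of $\R\mathrm P^2$ is familiar from Pu's systolic inequality \cite{Pu}. Holonomy was used in the Skyrme model, for a different purpose, by Atiyah and Manton \cite{AM}. Inequality \eqref{EHL} below is known from the work of Exner, Harrell and Loss \cite{EHL}. The calibration is a variant of the classical method of fields of Weierstrass.

\medskip The symmetrization is the subject of Section \ref{Sec:hol}. Theorems \ref{Thm:M} and \ref{Thm:S} are proved in Sections \ref{Sec:M} and \ref{Sec:S} respectively. The bound on $\Delta f_\star$ is established in Appendix \ref{App}, without numerical computations.

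\section{Holonomy along projective lines}\label{Sec:hol}

\subsection{Symmetric connections}

The form $A$ defines a connection $d+\frac12A$ on quaternion valued functions, acting by left multiplication, with curvature $\frac12F$. A \emph{symmetric connection} is a smooth pair $(A,g)$, with $g:\R^3\to\Sph^3$, such that
\begin{equation}\label{sym}
g(-x)=g(x)^{-1}\,,\quad-A_j(-x)=\big(g\,A_j\,g^{-1}-2\,\partial_jg\,g^{-1}\big)(x)\,.
\end{equation}
In other words, the connection is invariant under $(x,\psi)\mapsto(-x,g(x)\,\psi)$. There are two examples to keep in mind. Under \eqref{invM} we take $g=1$. Under \eqref{invS} we take $A=U^{-1}dU$ and $g=U$. In that case, as is well known, the Maurer--Cartan equation gives
\begin{equation}\label{MC}
F_{ij}=-\,A_i\times A_j\,,\quad|F|^2=\sum_{i<j}|\partial_iU\wedge\partial_jU|^2\,.
\end{equation}

Let $(e,e')$ be an orthonormal pair spanning a plane $P$, and let $c(\theta):=r\,(\cos\theta\,e+\sin\theta\,e')$. We write $\av\cdot$ for the mean value in $\theta$. The parallel transport $T(\theta)\in\Sph^3$ solves $T'=-\frac12A(c')\,T$ with $T(0)=1$. We define the \emph{holonomy}
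\[
H:=g(re)^{-1}\,T(\pi)=\exp\big(\tfrac\pi2\,(1-K)\,n\big)\,,\quad K\in[-1,1]\,,\quad n\in\Sph^2\,.
\]
By \eqref{sym} and uniqueness for linear differential equations,
\begin{equation}\label{mono}
T(\theta+\pi)=g(c(\theta))\,T(\theta)\,H\,.
\end{equation}
Hence moving the base point from $c(0)$ to $c(\theta)$ replaces $H$ by $T(\theta)\,H\,T(\theta)^{-1}$, and changing $e'$ into $-e'$ replaces $H$ by $H^{-1}$. It follows that $K=K_P(r)$ depends only on $P$ and $r$. It is a locally Lipschitz function, and $K_P(r)=1-O(r)$ as $r\to0$ if $g(0)=1$.

For $\xi:\R^3\setminus\{0\}\to\R^3$, we set $\tilde\xi(\theta):=T(\theta)^{-1}\,\xi(c(\theta))\,T(\theta)$. We split vectors into a component $\parallel$ along $n$ and a component $\perp$ in the plane $n^\perp\simeq\mathbb C$. If $|K|=1$, we agree that the whole vector is the $\parallel$ component. Let us call $\xi$ \emph{odd} if $\xi(-x)=-(g\,\xi\,g^{-1})(x)$. In that case \eqref{mono} gives $\tilde\xi(\theta+\pi)=-H^{-1}\,\tilde\xi(\theta)\,H$. Since conjugation by $H$ is the rotation of angle $\pi(1-K)$ about $n$, we conclude that
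\begin{equation}\label{freq}
\tilde\xi^{\,\parallel}\ \text{has frequencies in}\ 1+2\mathbb Z\,,\quad\tilde\xi^{\perp}\ \text{has frequencies in}\ K+2\mathbb Z\,.
\end{equation}

Finally, assume that the circle depends on a parameter $u$. Let $\nabla_uH:=\partial_uH+\frac12\,[A(\partial_uc(0)),H]$. Integrating the $\theta$-derivative of $T^{-1}\big(\partial_u+\frac12A(\partial_uc)\big)T$ over $(0,\pi)$, we obtain the usual formula
\begin{equation}\label{var}
\Omega:=2\,H^{-1}\nabla_uH=\int_0^\pi T^{-1}F(\partial_\theta c,\partial_uc)\,T\,d\theta\,.
\end{equation}
One has $\pi\,|\partial_uK|\le|\Omega|$ almost everywhere. Where $|K|<1$, the polar form of $H$ gives more precisely
\begin{equation}\label{polar}
|\Omega^\parallel|=\pi\,|\partial_uK|\,,\quad|\Omega^\perp|=2\cos\big(\tfrac\pi2K\big)\,|\nabla_un|\,.
\end{equation}

\subsection{A symmetrization inequality for the Yang--Mills energy}

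We denote by $dP$ the invariant probability measure on the planes through the origin. Taking the mean on each great circle and then integrating in $P$ amounts to averaging over the unit tangent bundle of the sphere. In particular, the mean of the square of a derivative along the circles is one half of the mean square of the tangential gradient.

\begin{proposition}\label{Prop:YM}
For any symmetric connection,
\[
\int_{\R^3}|F|^2\,dx\ge4\pi\int dP\int_0^\infty\Big(2\,K_P'^2+\frac{(1-K_P^2)^2}{r^2}\Big)\,dr\,.
\]
\end{proposition}

\noindent The first term is obtained by varying the radius. The second one is topological: a projective line which is turned by an angle $\pi$ about one of its points comes back with the opposite orientation.

\begin{proof}
Let $B(x):=r^2F(v_1,v_2)$, where $(v_1,v_2)$ is a positively oriented orthonormal basis of $x^\perp$. Then
\[
\int_{|x|=r}|F|^2=4\pi\int\Big(2\av{|F(\partial_\theta c,\partial_rc)|^2}+\frac1{r^2}\av{|B|^2}\Big)\,dP\,.
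\]
Formula \eqref{var} with $u=r$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{rad}
K_P'^2\le\av{|F(\partial_\theta c,\partial_rc)|^2}\,.
\end{equation}

Now fix $r$ and let $u=\phi$ be the angle of rotation of $e'$ about $e$. By \eqref{var}, $\Omega=\int_0^\pi\sin\theta\,\tilde B(\theta)\,d\theta$. If we use $c(\theta_0)$ as base point instead, then after parallel transport to $c(0)$ we get
\[
\Omega(\theta_0)=\int_0^\pi\sin\theta\,\tilde B(\theta_0+\theta)\,d\theta\,.
\]
This is a Fourier multiplier. At the frequency $\nu$ its modulus is $2\,|\cos(\pi\nu/2)|/|1-\nu^2|$, which is equal to $\pi/2$ if $\nu=\pm1$ and vanishes at the other odd integers. Since the antipodal map reverses the orientation of the sphere, $B$ is odd and \eqref{freq} applies. For $\nu\in K+2\mathbb Z$ we have $|1-\nu^2|\ge1-K^2$. Taking mean values in $\theta_0$, Parseval's identity yields
\begin{equation}\label{Parseval}
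\av{|\Omega^\parallel|^2}\le\frac{\pi^2}4\av{|\tilde B^\parallel|^2}\,,\quad\av{|\Omega^\perp|^2}\le\frac{4\cos^2(\frac\pi2K)}{(1-K^2)^2}\av{|\tilde B^\perp|^2}\,.
\end{equation}

Consider $Y:=(1-K^2)\,n$, which is a $C^1$ function of $H\in\Sph^3$. By \eqref{polar},
\[
|\partial_\phi Y|^2=\frac{4K^2}{\pi^2}\,|\Omega^\parallel|^2+\frac{(1-K^2)^2}{4\cos^2(\frac\pi2K)}\,|\Omega^\perp|^2\,.
\]
If $|K|=1$, this identity and \eqref{Parseval} remain true with the $\perp$ terms omitted. As $\phi\mapsto\phi+\pi$ changes $H$ into $H^{-1}$, the function $\phi\mapsto Y$ is antiperiodic. Wirtinger's inequality gives $\int_0^\pi|Y|^2\,d\phi\le\int_0^\pi|\partial_\phi Y|^2\,d\phi$. We integrate over all pairs $(e,e')$ against the Haar measure, which is invariant under the shifts in $\phi$ and in $\theta_0$. With \eqref{Parseval} we obtain
\begin{equation}\label{tan}
\int(1-K_P^2)^2\,dP\le\int\Big(K_P^2\av{|\tilde B^\parallel|^2}+\av{|\tilde B^\perp|^2}\Big)\,dP\le\int\av{|B|^2}\,dP\,.
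\end{equation}
The result follows from \eqref{rad} and \eqref{tan}.
\end{proof}

\section{Minimality of the monopole}\label{Sec:M}

In this section we prove Theorem \ref{Thm:M}. We take $g=1$ and may assume that the energy is finite.

\subsection{The lower bound}

Let $h_P(r):=\av{|\Phi|^2}^{1/2}$. The Cauchy--Schwarz and Jensen inequalities give
\[
h_P'^2\le\av{|D_r\Phi|^2}\,,\quad(h_P^2-1)^2\le\av{(|\Phi|^2-1)^2}\,.
\]
Since $\Phi$ is odd, we learn from \eqref{freq} that
\begin{equation}\label{Higgs}
\av{|D_\theta\Phi|^2}=\av{|\tilde\Phi'|^2}\ge\av{|\tilde\Phi^\parallel|^2}+K_P^2\av{|\tilde\Phi^\perp|^2}\ge K_P^2\,h_P^2\,.
\end{equation}
Together with Proposition \ref{Prop:YM}, these estimates prove that
\[
\mathcal M[A,\Phi]\ge4\pi\int\mathsf m[K_P,h_P]\,dP\,.
\]
We have $K_P(0)=1$ and $h_P(0)=0$. If $\mathsf m[K_P,h_P]$ is finite, then $h_P$ has a limit at infinity, which has to be $1$. Then $K_P\in\mathrm H^1(1,\infty)$, so that $K_P(\infty)=0$. Hence $\mathsf m[K_P,h_P]\ge\mathsf m_\lambda$.

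\subsection{The equality case}

Assume that $\mathcal M[A,\Phi]=4\pi\,\mathsf m_\lambda$. For almost every $P$, the pairs $(K_P,h_P)$ and $(|K_P|,h_P)$ minimize $\mathsf m$. They solve
\[
K''=K\,(K^2-1)\,r^{-2}+K\,h^2\,,\quad(r^2h')'=2\,K^2h+\lambda\,r^2\,(h^2-1)\,h\,.
\]
Uniqueness for the Cauchy problem shows that $h_P>0$ and $K_P>0$ on $(0,\infty)$. Also $K_P<1$ there, because $K''=h^2>0$ wherever $K=1$.

Equality in \eqref{tan} now forces $\tilde B^\parallel=0$, and thus $\partial_\phi K=0$ almost everywhere. The shifts in $\phi$ and $\theta_0$ generate the rotation group, so $K_P=K$ does not depend on $P$. In particular $0<K<1$ on every circle, $n$ is smooth, and all the equalities hold everywhere by continuity.

Let us use the radial gauge $\sum_jx_jA_j=0$, which preserves \eqref{invM}. Denote by $n(r,\theta)$ the axis of the holonomy based at $c(\theta)$. It is parallel along the circle. Equality in \eqref{rad} means that
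\[
\partial_r\big(A(c')\big)=F(\partial_rc,\partial_\theta c)=K'(r)\,n(r,\theta)\,.
\]
By \eqref{var} and \eqref{polar}, $n$ is independent of $r$. Hence $A(c')=(K-1)\,n$, and $n$ is also independent of $\theta$ because it is parallel.

On each sphere, the components of $A$ are therefore constant along geodesics, that is, they are Killing forms. This gives $A_x(v)=(K-1)\,r^{-2}\,O(x\times v)$ for a linear map $O$ with $O(e\times e')=n$. Thus $O$ is orthogonal and independent of $r$, and after a constant gauge transformation $O=\pm\,\mathrm{Id}$. The minus sign would give $|B|=(1-K)(3-K)>1-K^2$, contradicting equality in \eqref{tan}. So $A$ has the form \eqref{ansatz}.

Equality in \eqref{Higgs} implies that $\Phi\cdot(e\times e')=0$ on every circle, so $\Phi(x)$ is parallel to $x$. Equality in Jensen's inequality shows that $|\Phi|$ is radial. Hence $(A,\Phi)$ is of the form \eqref{ansatz}, which completes the proof of Theorem \ref{Thm:M}.\qed

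\section{Minimality of the Skyrmion}\label{Sec:S}

Let $U$ be as in Theorem \ref{Thm:S}, with finite energy. We use the symmetric connection $(U^{-1}dU,U)$ and define
\[
a_P(r):=\av{\Re U}\,.
\]
We first check that $U(0)=1$. By \eqref{invS}, $U(0)=\pm1$. If $U(0)=-1$, then $\omega:=\{\Re U>0\}$ is a bounded symmetric open set whose closure does not contain $0$. Up to sign, $\deg U$ is the Brouwer degree at $0$ of the odd map $\Im U$ on $\omega$. This degree is even: add to $\omega$ a small ball about $0$, on which the map is defined as the identity, and apply Borsuk's theorem. This contradicts our assumption. As a consequence,
\begin{equation}\label{bc}
K_P(r)=1-O(r)\quad\text{as}\quad r\to0\,,\quad a_P(r)\to-1\quad\text{as}\quad r\to\infty\,.
\end{equation}

\subsection{An inequality for symmetric loops}

\begin{lemma}\label{Lem:loop}
On every circle, with $K=K_P(r)$ and $a=a_P(r)$, we have
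\[
\av{|\partial_\theta U|^2}\ge1-K^2+2\,|K-a|\,.
\]
\end{lemma}

\noindent For a hedgehog the left-hand side is $1-a^2$. This forces $K=a$, so that equality holds.

\begin{proof}
In this proof a prime denotes $\partial_\theta$. Changing $U$ into $-U$ changes $(K,a)$ into $(-K,-a)$. It is therefore enough to prove that
\begin{equation}\label{half}
\av{|U'|^2}\ge2\,(1-a)-(1-K)^2\,.
\end{equation}
The function $\rho:=|1-U|$ is $\pi$-periodic, with $\av{\rho^2}=2\,(1-a)$ and $|\rho'|\le|U'|$. If $\rho$ vanishes somewhere, then $\av{\rho'^2}\ge\av{\rho^2}$ by the Dirichlet inequality on an interval of length $\pi$, and \eqref{half} follows.

Assume that $\rho>0$ and set $y:=\av{\rho^{-2}}^{-1}\in(0,4]$. If $\beta'=y\,\rho^{-2}$, then $\rho\,e^{i\beta}$ is antiperiodic, and Wirtinger's inequality reads
\begin{equation}\label{EHL}
\av{\rho'^2}+y\ge\av{\rho^2}\,.
\end{equation}

Next let $\psi:=1-U^{-1}$ and $\chi:=T^{-1}\psi/\rho\in\Sph^3$. We compute
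\[
\psi'+\tfrac12\,U^{-1}U'\,\psi=\tfrac12\,U^{-1}U'\,(1+U^{-1})\,.
\]
Taking squared norms, we get $\rho'^2+\rho^2\,|\chi'|^2=\frac14\,(4-\rho^2)\,|U'|^2$, whence
\[
4\,|\chi'|^2\le\big(4\,\rho^{-2}-1\big)\big(|U'|^2-\rho'^2\big)\,.
\]
Since $\psi(\theta+\pi)=-U(\theta)\,\psi(\theta)$, we have $\chi(\pi)=-H^{-1}\chi(0)$. The distance in $\Sph^3$ between these two points is $\frac\pi2\,(1+K)$. Hence $2\av{|\chi'|}\ge1+K$. With $S:=\av{|U'|^2-\rho'^2}\ge0$, the Cauchy--Schwarz inequality gives
\[
(1+K)^2\,y\le(4-y)\,S\,.
\]
By \eqref{EHL}, $\av{|U'|^2}-2\,(1-a)\ge S-y$. If $y=4$, then $K=-1$ and \eqref{half} holds. If $y<4$, then
\[
S-y\ge\frac{4\,(1+K)^2}{4-y}+(4-y)-(1+K)^2-4\ge4\,(1+K)-(1+K)^2-4=-(1-K)^2\,.\qedhere
\]
\end{proof}

\subsection{Reduction to two radial profiles}

By the Cauchy--Schwarz inequality, $|a_P'|^2\le(1-a_P^2)\av{|\partial_rU|^2}$. Thus $f_P:=\arccos a_P$ is locally Lipschitz and
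\begin{equation}\label{radS}
f_P'^2\le\av{|\partial_rU|^2}\,.
\end{equation}
Collecting \eqref{MC}, Proposition \ref{Prop:YM}, Lemma \ref{Lem:loop} and \eqref{radS}, we obtain
\begin{equation}\label{red}
\mathcal E[U]\ge4\pi\int\mathsf r[f_P,K_P]\,dP\,,
\end{equation}
where
\[
\mathsf r[f,K]:=\int_0^\infty\Big(r^2f'^2+4\,|K-\cos f|+2\,(1-K^2)+2\,K'^2+\frac{(1-K^2)^2}{r^2}\Big)\,dr\,.
\]
The energy of a hedgehog is $4\pi\,\mathsf r[f,\cos f]$. In particular, $\mathcal E[U_\star]=4\pi\,\mathsf r[f_\star,K_\star]$ with $K_\star:=\cos f_\star$.

\subsection{A calibration}

Let us define
\[
X:=\frac{r\,f_\star'}{\sin f_\star}\,,\quad Z:=\frac{(r^2f_\star')'}{2\sin f_\star}\,.
\]
Equation \eqref{ODE} can be rewritten as
\begin{equation}\label{Keq}
K_\star''+\frac{K_\star\,(1-K_\star^2)}{r^2}=Z-K_\star\,.
\end{equation}
The function $X$ tends to $1$ at the origin and to $2$ at infinity, so it is bounded. The next estimate is proved in Appendix \ref{App}.

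\begin{lemma}\label{Lem:Z}
For all $r>0$, we have $K_\star<Z<1$.
\end{lemma}

\begin{proposition}\label{Prop:cal}
Let $f:(0,\infty)\to[0,\pi]$ and $K:(0,\infty)\to[-1,1]$ be locally Lipschitz, with $K=1-O(r)$ as $r\to0$ and $f\to\pi$ as $r\to\infty$. Then $\mathsf r[f,K]\ge\mathsf r[f_\star,K_\star]$, with equality only if $(f,K)=(f_\star,K_\star)$.
\end{proposition}

\begin{proof}
We may assume that $\mathsf r[f,K]$ is finite. For $k\in(-1,1)$, let $R(k)$ be the radius at which $K_\star=k$. We regard $X$ and $Z$ as functions of $k$ and set $Q(k):=(1-k^2)\,X(k)$, which is the value of $-r\,K_\star'$ at $r=R(k)$. For $b\in[-1,1]$ we have
\begin{align*}
2\int_{-1}^bX\,dk-(1-b^2)\,X(b)^2&=4\int_{-1}^bZ\,dk\,,\\
4\int_b^1Q\,dk-2\,Q(b)^2+(1-b^2)^2&=4\int_b^1R^2\,(Z-k)\,dk\,.
\end{align*}
Indeed, after differentiation in $b$ the first identity is the definition of $Z$ and the second one is \eqref{Keq}. With $a:=\cos f$, they can be put in the form
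\begin{align*}
r^2f'^2&=\big(rf'-X(a)\sin f\big)^2-\frac d{dr}\Big(2\,r\int_{-1}^aX\,dk\Big)+4\int_{-1}^aZ\,dk\,,\\
2\,K'^2+\frac{(1-K^2)^2}{r^2}&=2\,\Big(K'+\frac{Q(K)}r\Big)^2+\frac d{dr}\Big(\frac4r\int_K^1Q\,dk\Big)+\frac4{r^2}\int_K^1R^2\,(Z-k)\,dk\,.
\end{align*}

Since $|Z|<1$, we have
\[
4\int_{-1}^aZ\,dk+4\,|K-a|+2\,(1-K^2)\ge4\int_{-1}^K(Z-k)\,dk\,,
\]
with equality only if $a=K$. Since $Z>k$, we also have
\[
4\int_{-1}^K(Z-k)\,dk+\frac4{r^2}\int_K^1R^2\,(Z-k)\,dk\ge4\int_{-1}^1(Z-k)\,\min\Big\{1,\frac{R^2}{r^2}\Big\}\,dk=:V(r)\,.
\]
Here equality holds only if $K=K_\star(r)$, because $R(k)>r$ if and only if $k<K_\star(r)$.

The total derivatives do not contribute to the integral. At the origin this follows from $\int_K^1Q\,dk=O\big((1-K)^2\big)=O(r^2)$. At infinity, the inequality $1-a^2\le1-K^2+2\,|K-a|$ and $a\to-1$ show that $1+a$ is integrable. Hence $r\,(1+a)\to0$ along a sequence, which suffices.

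Altogether, $\mathsf r[f,K]\ge\int_0^\infty V\,dr$, and equality requires $a=K=K_\star$. For $(f_\star,K_\star)$ both squares vanish and every step is an equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:S}]
The inequality $\mathcal E[U]\ge\mathcal E[U_\star]$ follows from \eqref{bc}, \eqref{red} and Proposition \ref{Prop:cal}. In case of equality, we get $a_P=K_P=K_\star$ and
\[
\av{|\partial_\theta U|^2}=1-K_\star^2\,,\quad\av{|\partial_rU|^2}=f_\star'^2
\]
on almost every circle, hence on every circle by continuity. Since $\Im U$ is antiperiodic and $\Re U$ is $\pi$-periodic, Wirtinger's inequality gives
\[
\av{|\partial_\theta U|^2}\ge1-a_P^2+3\av{(\Re U-a_P)^2}\,.
\]
Therefore $U=\cos f_\star+\sin f_\star\,\nu$ for some $\Sph^2$-valued map $\nu$, and the radial equality shows that $\partial_r\nu=0$. As $U$ is differentiable at the origin and $f_\star'(0)>0$, $\nu$ is the restriction to $\Sph^2$ of a linear map, which has to be orthogonal. The converse is clear.
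\end{proof}

\appendix
\section{A pointwise bound on the profile}\label{App}

Here we prove Lemma \ref{Lem:Z}. We write $K=K_\star$, $s=\sin f_\star$, $w=s^2/r^2$, and a dot denotes the derivative in $t=\log r$. From the definitions and \eqref{ODE},
\begin{gather}
\dot K=-s^2X\,,\quad\dot w=2\,w\,(KX-1)\,,\quad\dot X=2\,Z-X-KX^2\,,\label{sys}\\
(1+2w)\,(Z-K)=w\,(2X-K-KX^2)\,.\label{Zf}
\end{gather}
It follows that
\begin{gather}
(1+2w)\,\dot X=2K-X-KX^2+2\,w\,(X+K-2KX^2)\,,\label{Xdot}\\
D:=(1+2w)\,(1-Z)=1-K-w\,N\,,\quad N:=(X-1)\,(2-K-KX)\,.\label{D}
\end{gather}
At the origin, $X$ and $K$ are smooth functions of $r^2$, and $w\to w_0:=f_\star'(0)^2$. Expanding \eqref{Xdot} we find
\begin{equation}\label{origin}
X=1+\frac{2w_0-1}{5\,(2w_0+1)}\,(1-K)+O\big((1-K)^2\big)\,.
\end{equation}

\medskip\noindent\emph{Step 1: $KX<1$, $X\ge1$ and $Z>K$.} Wherever $KX\ge1$, \eqref{Xdot} shows that $\dot X<0$, so that $KX$ is strictly decreasing. Since $KX\to1$ as $t\to-\infty$, this never happens. Hence $KX<1$ and $w$ is strictly decreasing.

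At a point where $X=1$, we have $(1+2w)\,\dot X=(1-K)\,(2w-1)$. Suppose that $X<1$ at some time. If $w\le\frac12$ at that time, then $X<1$ at all later times, whereas $X\to2$. If $w>\frac12$, then $X<1$ at all earlier times and $w_0>\frac12$, against \eqref{origin}. So $X\ge1$.

As $KX^2<X$ and $K<X$, \eqref{Zf} gives $Z>K$. It remains to prove that $D>0$.

\medskip\noindent\emph{Step 2: $D>0$ where $K\le0$.} We use $K$ as the independent variable, put $\kappa:=-K\in[0,1)$, and define
\[
G:=X^2+w\,\Big(2X^2-\frac\kappa{1+\kappa}\Big)\,,\quad\mathcal G:=s^2\,(G-2)=\mathcal H+(1+K)\,w\,.
\]
Here $\mathcal H:=(r^2+2s^2)\,f_\star'^2-2s^2-s^4/r^2$ is the Hamiltonian of \eqref{ODE}, which satisfies $d\mathcal H/dK=2X-2w/X$. Using \eqref{sys} and expressing $w$ in terms of $G$, we obtain
\[
\frac{d\mathcal G}{dK}=2X+\varphi(X)\,\Big(\frac GX-X\Big)\,,\quad\varphi(X):=\frac{(1+3\kappa)\,X-2\kappa}{2\,(1+\kappa)\,X^2-\kappa}\,.
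\]
For $X\ge1$ we have $\varphi(X)\le\varphi(1)=\frac{1+\kappa}{2+\kappa}$. Indeed, after clearing denominators the difference vanishes at $X=1$, and its derivative is at least $2+\kappa+\kappa^2$. The function $X\mapsto2X+\varphi(1)\,(G/X-X)$ is convex and $1\le X\le\sqrt G$. Therefore
\begin{equation}\label{Gprime}
\frac{d\mathcal G}{dK}\le\max\Big\{2+\frac{1+\kappa}{2+\kappa}\,(G-1)\,,\ 2\sqrt G\Big\}\,.
\end{equation}

We compare $\mathcal G$ with
\[
\Theta:=4\,(1+K)+\tfrac23\,(1+K)^2=s^2\,(\alpha-2)\,,\quad\alpha:=\frac{20+4\kappa}{3\,(1+\kappa)}\in\big[4,\tfrac{20}3\big]\,.
\]
If $G=\alpha$, both terms in \eqref{Gprime} are at most $d\Theta/dK=\frac13\,(16-4\kappa)$. These two inequalities amount respectively to
\[
(1-\kappa)\,(3+4\kappa)\ge0\quad\text{and}\quad(1-\kappa)\,(1+6\kappa-\kappa^2)\ge0\,.
\]
The right-hand side of \eqref{Gprime} is increasing in $G$, with slope at most $\frac23$ for $G\ge\alpha$. Hence
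\[
\frac d{dK}\,(\mathcal G-\Theta)\le\frac2{3\,s^2}\,(\mathcal G-\Theta)_+\,,
\]
and $\big(\frac{1-K}{1+K}\big)^{1/3}(\mathcal G-\Theta)_+$ is nonincreasing in $K$. It tends to $0$ as $K\to-1$, because $\mathcal G=O(1+K)$ by \eqref{asym}. We conclude that $G\le\alpha$, and in particular that $X<2.6$.

Assume now that $D\le0$ at a point where $K\le0$. By \eqref{D}, $X>1$ and
\[
w\ge\frac{1+\kappa}{(X-1)\,(2+\kappa+\kappa X)}\,.
\]
For $1\le X\le2.6$ we have
\[
(1+\kappa)\,\big(2\,(1+\kappa)\,X^2-\kappa\big)-X^2\,(2+\kappa+\kappa X)=\kappa\,\big((3-X)\,X^2-1+\kappa\,(2X^2-1)\big)\ge0\,.
\]
It follows that
\[
\frac{20+4\kappa}3\ge(1+\kappa)\,G\ge\kappa\,X^2+\frac{X^3}{X-1}\,.
\]
If $X^2\ge\frac43$, this contradicts $X^3/(X-1)\ge\frac{27}4$. If $X^2<\frac43$, then $X<\frac65$ and $X^3/(X-1)>8$, which is again a contradiction.

\medskip\noindent\emph{Step 3: $D>0$ everywhere.} Otherwise, by Step 2, $D$ has a last zero $t_1$, at which $K_1:=K(t_1)>0$ and $\dot D\ge0$. At a zero of $D$ we have $Z=1$ and $X>1$, and \eqref{sys} gives
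\[
\frac{\dot D}w=-\,(1+K)\,X\,(X-1)^2+2\,(1-KX)\,(3X-4+K)\,.
\]
Hence $X>\frac13\,(4-K)$ at $t_1$. Since $N$ is increasing in $X$ for $X<1/K$, we get $N>\frac19\,(1-K)^2\,(6-K)$ at $t_1$. Let $\mu:=w/(1+K)^2$. Using $w=(1-K)/N$ and $(1+K)\,(6-K)\ge6$, we find
\begin{equation}\label{mu1}
\mu(t_1)<\frac3{2\,(1-K_1^2)}\,.
\end{equation}

Next we set $u:=3+2K$ and $\bar X:=(4+K)/u=1+(1-K)/u$. We have $X<\bar X$ near $t=-\infty$ by \eqref{origin}. At $t_1$ we have $X>\bar X$, because $u>3$. Let $t_2<t_1$ be the first time at which $X=\bar X$. At that time $\dot X\ge5\,s^2X/u^2$, that is,
\[
2\,(Z-1)\ge\delta:=\bar X+K\bar X^2+\frac{5\,s^2\bar X}{u^2}-2=\frac{2\,(1-K)^2\,(1+3K+K^2)}{u^3}>0\,.
\]
By \eqref{D}, this implies $w\,(N-\delta)\ge1-K$. At $X=\bar X$,
\[
N-\delta=\frac{(1-K)^2\,(16+15K+4K^2)}{u^3}\le\frac{16\,(1-K)^2}{27\,(1+K)}\,,
\]
because $16\,u^3-27\,(1+K)\,(16+15K+4K^2)=27K+63K^2+20K^3\ge0$. Since $K(t_2)>K_1>0$, we obtain
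\[
\mu(t_2)\ge\frac{27}{16\,(1-K_1^2)}\,.
\]
But $\dot\mu=2\,\mu\,(X-1)\ge0$, so that $\mu(t_2)\le\mu(t_1)$. This contradicts \eqref{mu1} and completes the proof.\qed

\end{document}
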